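\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\ex}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[The Shanks--R\'enyi race over function fields]{The Shanks--R\'enyi prime number race over function fields, without the linear independence hypothesis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a sufficiently large prime power $q$ and an integer $r\geq 2$, and let $m\in\F_q[T]$ be any irreducible polynomial of large degree. We solve, unconditionally, the Shanks--R\'enyi problem for races between $r$ residue classes modulo $m$. All $r!$ orderings occur with positive lower density, unless the symmetries of $m$ force a tie in every degree. Almost all $m$ have no non-trivial symmetry, and for these the result covers every race. We also determine the range of the large deviations of the limiting distribution: its support contains a cube of side $|m|^{1-o(1)}$, and the exponent $1$ is best possible.
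\end{abstract}

\maketitle

\section{Introduction}

The race problem of Shanks and R\'enyi (see \cite{KT}) asks whether, for any distinct reduced residues $a_1,\dots,a_r$ modulo $k$, the inequalities
$$\pi(x;k,a_1)>\pi(x;k,a_2)>\dots>\pi(x;k,a_r)$$
hold for arbitrarily large $x$. M. Rubinstein and P. Sarnak \cite{RS} showed that they do, assuming the Generalized Riemann Hypothesis GRH and the hypothesis LI that the ordinates of the zeros are linearly independent over $\mathbb Q$. Their proof goes through a limiting distribution, whose large deviations were estimated by Y. Lamzouri \cite{La} under the same two hypotheses. On GRH alone the problem is open, even for $r=2$. The available results concern small moduli or the class $1$ (J. Kaczorowski \cite{Ka}), or retain a weak form of LI (G. Martin and N. Ng \cite{MN}).

In $\F_q[T]$ the Riemann Hypothesis is Weil's theorem, so that LI is the only obstacle. The purpose of this paper is to remove it. By a prime we mean a monic irreducible polynomial. Let $m$ be a prime of degree $n$, and put
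$$F=\F_q[T]/(m),\qquad G=F^*,\qquad M=|G|=q^n-1.$$
For $a\in G$, let $\pi(N;m,a)$ count the primes $P\equiv a\bmod m$ of degree at most $N$, and let $\pi^*(N;m,a)$ count those of degree exactly $N$. Define
$$E(N;m,a)=\frac{N}{q^{N/2}}\Big(M\pi(N;m,a)-\sum_{b\in G}\pi(N;m,b)\Big).$$
The vector $(E(N;m,a_j))_{j\leq r}$ has a limiting distribution $\mu_{m;a_1,\dots,a_r}$ as $N$ runs over the positive integers. We write $\mu^*_{m;a_1,\dots,a_r}$ for its analogue for $\pi^*$.

B. Cha \cite{Cha} introduced these races and studied them under LI. Also under LI, Y. Sedrati \cite{Se} obtained asymptotic formulas for the densities of the orderings. He gave examples in which LI fails and a density vanishes; see \cite{BDKL} for further exceptional behavior. Unconditionally, E. Kowalski \cite{Ko} proved linear independence for the zeros attached to a typical quadratic character when $q$ is large in terms of the degree. C. Perret-Gentil \cite{PG} treated typical sets of $o(\log|m|)$ characters to a modulus $m=T^n$, as $q\to\infty$. A race between individual classes involves about $|m|$ characters at once, and is out of reach of these results.

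There is an evident obstruction. A \emph{symmetry} of $m$ is a ring automorphism $\sigma$ of $\F_q[T]$ with $\sigma(m)\in\F_q^*m$. Let $\lambda_\sigma$ be the leading coefficient of the linear polynomial $\sigma(T)$. The map $P\mapsto\lambda_\sigma^{-N}\sigma(P)$ permutes the primes of degree $N$, so
\begin{equation}\label{tie}
\pi^*(N;m,a)=\pi^*(N;m,\lambda_\sigma^{-N}\sigma(a)).
\end{equation}
(Ties in these races are the subject of \cite{Ba}.) We call a tuple $(a_1,\dots,a_r)$ of distinct elements of $G$ \emph{degenerate} if, for every $N$, there are $i\neq j$ and a symmetry $\sigma$ with $a_j=\lambda_\sigma^{-N}\sigma(a_i)$. Our main result says that there is no other obstruction.

\begin{Thm}
There is an absolute constant $q_0$ with the following property. Fix a prime power $q\geq q_0$ and an integer $r\geq2$. Let $m\in\F_q[T]$ be a prime of degree $n\geq n_0(q,r)$. Then for every non-degenerate tuple of distinct reduced residues $a_1,\dots,a_r$ modulo $m$, the set of $N$ for which
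$$\pi(N;m,a_1)>\pi(N;m,a_2)>\dots>\pi(N;m,a_r)$$
has positive lower density. The same is true with $\pi^*$ in place of $\pi$.
\end{Thm}

By \eqref{tie}, the condition is necessary as well as sufficient for $\pi^*$. A non-trivial automorphism of $\F_q[T]$ is a symmetry of only $O_q(q^{n/2})$ polynomials of degree $n$. Hence, for all but $O_q(q^{n/2})$ primes of degree $n$, \emph{every} race with $r$ contestants takes \emph{every} ordering.

We deduce Theorem 1 from a result on large deviations. Within a range that is nearly as large as possible, the $r$ error terms can be prescribed independently.

\begin{Thm}
Under the hypotheses of Theorem 1, the supports of $\mu_{m;a_1,\dots,a_r}$ and $\mu^*_{m;a_1,\dots,a_r}$ contain the cube
$$|{\bf x}|_\infty\leq q^n\exp\left(-\frac{Cn}{\log n}\right),$$
where $C$ depends only on $q$ and $r$. They are contained in the cube $|{\bf x}|_\infty\leq 2nq^n$.
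\end{Thm}

To describe the proof we recall some standard facts (see \cite{Ro}). Let $\cM_N$ and $\cP_N$ be the sets of monic polynomials and of primes of degree $N$, and let $|f|=q^{\deg f}$. For a character $\chi$ of $G$, put $\vartheta=1$ if $\chi$ is trivial on $\F_q^*$ and $\vartheta=0$ otherwise, and put $n_\chi=n-1-\vartheta$. If $\chi\neq\chi_0$ and $S_N=\sum_{f\in\cM_N}\chi(f)$, then
$$L(u,\chi)=\sum_{N<n}S_Nu^N=(1-u)^\vartheta\prod_{j=1}^{n_\chi}(1-\alpha_ju),\qquad|\alpha_j|=\sqrt q,$$
and
\begin{equation}\label{expl}
\psi_N(\chi):=\sum_{f\in\cM_N}\Lambda(f)\chi(f)=-\sum_j\alpha_j^N-\vartheta.
\end{equation}
We write $\Pi_\chi(x)=\prod_j(x-\alpha_j)$ and $\zeta=e^{2\pi i/M}$.

The phases $(\alpha_j/\sqrt q)^N$ equidistribute in a compact group which we cannot determine. However, as in Serre's theory of Frobenius tori, each $p$-adic valuation gives a one-parameter subgroup of it. We start at a small value of $N$, where the race is nearly level, and move along combinations of these subgroups, each of which advances essentially one contestant. Stickelberger's theorem gives only the sum of the valuations of the roots of $\Pi_\chi$. The following auxiliary result lets us pass from this sum to the individual roots.

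\begin{Thm}
Fix a prime power $q\geq q_0$ and a real number $C_0>0$. Let $m$ be a prime of sufficiently large degree $n$, and let $\chi$ be a character modulo $m$ of order at least $M\exp(-C_0n/\log n)$. Then $\Pi_\chi$ is irreducible over $\mathbb Q(\zeta)$.
\end{Thm}

The size of $q$ matters only in Theorem 3, and the value of $q_0$ that we obtain is very large. Our method does not give the asymptotic size of the densities, and it says nothing about the race over the integers.

Throughout, $q$ is fixed, $n$ is large, and $\nu=n/\log n$. We write $U\lesssim V$ for $|U|\leq e^{O(\nu)}V$. Implied constants may depend on $q$ and $C_0$ in Sections 2 and 3, and on $q$ and $r$ in Section 4. We write $U\preccurlyeq V$ if $|U|\leq 2^{cn}V$ for all large $n$, with an \emph{absolute} constant $c$. The divisor function is $\tau$. The divisor bound gives $2^{\omega(M)}\leq\tau(M)\lesssim1$, and $\tau(f)\lesssim1$ for $\deg f\leq n$.

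\section{Sparse cyclotomic integers and factors of large degree}

In this section and the next, $\chi$ is as in Theorem 3, so that $Z:=|\ker\chi|\lesssim1$. We suppose, for a contradiction, that $\Pi_\chi$ has a monic irreducible factor $Q$ over $\mathbb Q(\zeta)$ of degree $1\leq d\leq n/2$. Let $\alpha$ be a root of $Q$. Let $\ex$ denote the average over the complex embeddings of $\mathbb Q(\zeta,\alpha)$, and put $\|w\|^2=\ex|w|^2$. Define $c_N,h_N\in\mathbb Z[\zeta]$ by
$$c_N=\sum_{Q(\alpha')=0}\alpha'^N,\qquad\sum_{N\geq0}h_Nu^N=\prod_{Q(\alpha')=0}(1-\alpha'u)^{-1}.$$
In every embedding $|c_N|\leq dq^{N/2}$ and $|h_N|\leq2^{N+d}q^{N/2}$.

The letter $\xi$ denotes an $M$-th root of unity, and $\kappa(\xi)=1/\phi(k)$ if $\xi$ has order $k$. Then
$$|\ex\xi|\leq\kappa(\xi),\qquad\sum_\xi\kappa(\xi)=\tau(M),\qquad\kappa(\xi\xi')\geq\kappa(\xi)\kappa(\xi').$$
Our first lemma goes back to J. W. S. Cassels \cite{Ca} and J. H. Loxton \cite{Lo}.

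\begin{lem}\label{sparse}
Every $w\in\mathbb Z[\zeta]$ can be written as $\sum_\xi w(\xi)\xi$ with $w(\xi)\in\mathbb Z$ and $\sum_\xi w(\xi)^2\leq2^{\omega(M)}\|w\|^2$. Consequently
\begin{equation}\label{l1}
\sum_{g\in G}|\ex\chi(g)\overline w|\lesssim\|w\|^2\quad\text{and}\quad\sum_{g\in G}|\ex\chi(g)\overline w|^2\lesssim\|w\|^2.
\end{equation}
\end{lem}

\begin{proof}
We prove the first claim for all positive integers $M$, by induction. Let $M=\ell M'$ with $\ell$ prime. If $\ell\mid M'$, then $w=\sum_{0\leq i<\ell}w_i\zeta^i$ with $w_i\in\mathbb Z[\zeta^\ell]$, and $\|w\|^2=\sum\|w_i\|^2$. If $\ell\nmid M'$, then $w=\sum_{0\leq i<\ell}w_i\zeta^{iM'}$ with $w_i\in\mathbb Z[\zeta^\ell]$, and
$$(\ell-1)\|w\|^2=\sum_{i<j}\|w_i-w_j\|^2.$$
So for some $j$ we have $\sum_i\|w_i-w_j\|^2\leq2\|w\|^2$, and we may replace each $w_i$ by $w_i-w_j$. In both cases we apply the induction hypothesis to the $w_i$. The bounds \eqref{l1} follow on convolving with $\kappa$, since $|w(\xi)|\leq w(\xi)^2$.
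\end{proof}

\begin{lem}\label{farey}
For $g\in G$, the number of coprime pairs $(u,v)\in\cM_t\times\cM_{t'}$ with $u\equiv gv\bmod m$ is at most $\max(1,q^{t+t'-n})$.
\end{lem}

\begin{proof}
Fix one such pair $(u_0,v_0)$. For any other, $uv_0-u_0v$ is a multiple of $m$ of degree less than $t+t'$. It determines $u$ modulo $u_0$, and hence determines $u$ and $v$.
\end{proof}

The next lemma shows that a product of two cyclotomic integers cannot be concentrated on the primes.

\begin{lem}\label{bilinear}
Let $\mathcal F\subset G$, $g_0\in G$ and $\sA,\sB\in\mathbb Z[\zeta]$, and put $\Sigma=\sum_{f\in\mathcal F}|\ex\chi(g_0f)\overline{\sA\sB}|$.

\textup{(i)} If every $g\neq1$ has at most $R$ representations $f/f'$ with $f,f'\in\mathcal F$, then
$$\Sigma\lesssim\|\sA\|\|\sB\|^2+\|\sA\|^2\|\sB\|\sqrt R.$$

\textup{(ii)} Let $\mathcal F=\cP_j$, where $j=n-k$ and $1\leq k\leq n/2$. If $0\leq t\leq j$, $\|\sA\|^2\preccurlyeq q^t$ and $\|\sB\|^2\preccurlyeq q^{j-t}$, then
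$$\Sigma\preccurlyeq q^j\left(q^{-t/2}+q^{-(j-t)/3}+q^{-(2k-t)/3}+q^{-(k-7t/8)/3}\right).$$
\end{lem}

\begin{proof}
Expand $\sA$ and $\sB$ by Lemma \ref{sparse}, and put $D(\xi)=\sum_{f\in\mathcal F}|\sA(\chi(f)/\xi)|$. Then
$$\Sigma\leq\sum_{\xi'}\kappa(\xi')\sum_\xi|\sB(\xi)|\,D(\xi\xi'/\chi(g_0)).$$
For $s=2,3$, let $D_s$ be the part of the expansion of $D^s$ in which the $s$ elements of $\mathcal F$ are distinct. We have $D^s\leq3(\max|\sA(\xi)|)D^{s-1}+D_s$, and so $D\leq3\max|\sA(\xi)|+D_s^{1/s}$. Since the $\sB(\xi)$ are integers, H\"older's inequality gives
\begin{equation}\label{holder}
\Sigma\lesssim\|\sA\|\|\sB\|^2+\|\sB\|^{2-2/s}\Big(\sum_\xi D_s(\xi)\Big)^{1/s}.
\end{equation}
Part (i) follows, because $\sum D_2(\xi)\leq ZR(\sum|\sA(\xi)|)^2\lesssim R\|\sA\|^4$.

For (ii), restrict $\xi$ to one of the $Z$ cosets $\xi_0\chi(G)$, and put $\tilde\sA(g)=|\sA(\chi(g)/\xi_0)|$. Both $\sum\tilde\sA(g)$ and $\sum\tilde\sA(g)^2$ are $\preccurlyeq q^t$. The coset contributes to $\sum D_3(\xi)$ at most
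$$\sum_{g_1,g_2,g_3\in G}\tilde\sA(g_1)\tilde\sA(g_2)\tilde\sA(g_3)\,\mathcal N(g_1,g_2,g_3).$$
Here $\mathcal N$ counts the triples of distinct elements of $\cP_j$ in the lattice of vectors of $\F_q[T]^3$ that are proportional to $(g_1,g_2,g_3)$ modulo $m$.

Call $(g_1,g_2,g_3)$ special if $\sum w_ig_i\equiv0\bmod m$ for some polynomials $w_i$ of degree less than $t/4$, not all zero. One coordinate of a special triple takes $O(q^{3t/4})$ values once the other two are given. By the Cauchy--Schwarz inequality, the special triples therefore have total weight $\preccurlyeq q^{2t+t/2+3t/8}=q^{3t-t/8}$. For these we use the bound $\mathcal N\leq q^{j-k}$ of Lemma \ref{farey}.

Now take a triple that is not special. The lattice has determinant $m^2$. It has a reduced basis ${\bf b}_1,{\bf b}_2,{\bf b}_3$ (see \cite{Le}): the degrees $l_1\leq l_2\leq l_3$ of the ${\bf b}_i$ have sum $2n$, and $\deg\sum f_i{\bf b}_i=\max(\deg f_i+l_i)$. If $l_2>j$ then $\mathcal N\leq1$. If $l_3\leq j$ then $\mathcal N\ll q^{3j-2n}=q^{j-2k}$. Otherwise $\mathcal N\ll q^{2j-l_1-l_2}$. In this last case, if $\mathcal N>0$, then $({\bf b}_1\times{\bf b}_2)/m$ is a relation among the $g_i$. Hence $l_1+l_2-n\geq t/4$, and $\mathcal N\ll q^{j-k-t/4}$. Altogether
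$$\sum_\xi D_3(\xi)\preccurlyeq q^{3t}\left(1+q^{j-2k}+q^{j-k-t/8}\right),$$
and (ii) follows from \eqref{holder}.
\end{proof}

\begin{lem}\label{rec}
Let $a\geq d$ be an integer. There are $\sA_t\in\mathbb Z[\zeta]$ with $\|\sA_t\|\leq3^aq^{t/2}$ such that, for all $N\geq a$,
$$c_N=\sum_{a-d<t\leq a}\sA_tc_{N-t}\quad\text{and}\quad h_N=\sum_{a-d<t\leq a}\sA_th_{N-t}.$$
\end{lem}

\begin{proof}
Define $\sA_t$ by $x^a\equiv\sum_{a-d<t\leq a}\sA_tx^{a-t}\bmod Q$. The recurrences hold because $c_N$ and $h_N$ are fixed linear combinations of the $N$-th powers of the roots $\alpha_1,\dots,\alpha_d$ of $Q$. By Newton's interpolation formula, the remainder of $x^a$ equals $\sum_{k<d}H_{a-k}(\alpha_1,\dots,\alpha_{k+1})\prod_{l\leq k}(x-\alpha_l)$, where $H_i$ is the complete symmetric polynomial of degree $i$. Thus $|\sA_t|\leq q^{t/2}\sum_k\binom ak2^k\leq3^aq^{t/2}$ in every embedding.
\end{proof}

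\begin{pro}\label{large}
We have $d\ll n/\log q$, with an absolute implied constant.
\end{pro}

\begin{proof}
We may assume that $d\geq n/\log q$. Put $k=\lfloor0.95d\rfloor$ and $j=n-k\geq1.05d$. The product of $L(u,\chi)$ and $\sum h_Nu^N$ is a polynomial of degree $n-1-d<j$. Hence
$$\sum_{N=0}^j\ \sum_{f\in\cM_{j-N}}\sum_{P\in\cP_j}\ex\,\chi(P/f)\overline{h_N}=0.$$
The terms with $N=0$ and $f=P$ contribute $|\cP_j|$. In all other terms $f$ and $P$ are coprime. By \eqref{l1} and Lemma \ref{farey}, those with a given $N\leq j-d/400$ contribute
$$\preccurlyeq q^N\max(1,q^{2j-N-n})\leq q^{j-d/400}.$$
For $N>j-d/400$ we fix $f$, in at most $q^{d/400}$ ways, and apply Lemma \ref{rec} with $a=\lfloor1.02d\rfloor$. The resulting $t$ satisfy
$$t\geq0.01d,\quad j-t\geq0.03d,\quad2k-t\geq0.8d,\quad k-7t/8\geq0.05d.$$
By Lemma \ref{bilinear}(ii), the sum over $P$ is $\preccurlyeq q^{j-d/200}$. We conclude that $|\cP_j|\preccurlyeq q^{j-d/400}$, that is, $q^{d/400}\preccurlyeq1$.
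\end{proof}

\section{Factors of small degree: Proof of Theorem 3}

Let $c_0$ be a small absolute constant. By Proposition \ref{large} we have $d\leq c_0n$, if $q_0$ is large enough. All polynomials in this section are monic. Put $X_u=\chi(u)\alpha^{-\deg u}$ and
$$C(K,b)=\sum_{\substack{(u,v)=1\\\deg u\leq K,\ \deg v\leq b}}X_u\overline{X_v}.$$
We shall show that these sums have a very small mean, and then sieve them until only the term $u=v=1$ is left. If $s\geq s'$ then $\alpha^{-s}\overline\alpha^{-s'}=q^{-s}\overline\alpha^{s-s'}$, and since $Q$ is irreducible,
\begin{equation}\label{toc}
\ex\,\chi(g)\alpha^{-s}\overline\alpha^{-s'}=\frac{1}{dq^s}\,\ex\,\chi(g)\overline{c_{s-s'}}.
\end{equation}
Hence \eqref{l1} gives, for all $s,s'\geq0$,
\begin{equation}\label{mixed}
\sum_{g\in G}\big|\ex\,\chi(g)\alpha^{-s}\overline\alpha^{-s'}\big|\lesssim q^{-\min(s,s')}.
\end{equation}
We first express the vanishing of $L(1/\alpha,\chi)$ in a form that does not involve the root number.

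\begin{lem}\label{ident}
Let $C^*(K,b)=\sum_{i,i'\geq0}(\vartheta/\alpha)^i(\vartheta/\overline\alpha)^{i'}C(K-i,b-i')$. Then $C^*(K,b)=0$ whenever $K,b\geq0$ and $K+b=n_\chi$.
\end{lem}

\begin{proof}
Write $\prod_{j\leq n_\chi}(1-\alpha_ju)=\sum\ell_iu^i$ and $B_K=\sum_{i\leq K}\ell_i\alpha^{-i}$. We have $\ell_{n_\chi-i}=\ell_{n_\chi}q^{-i}\overline{\ell_i}$ and $B_{n_\chi}=0$. With $\epsilon=\ell_{n_\chi}\alpha^{-n_\chi}$, it follows that $B_K=-\epsilon\overline{B_{b-1}}$ and $B_{K-1}=-\epsilon\overline{B_b}$. Therefore
$$B_K\overline{B_b}-B_{K-1}\overline{B_{b-1}}=0.$$
On the other hand, $B_K=\sum_{i\geq0}(\vartheta/\alpha)^i\sum_{\deg u\leq K-i}X_u$. We sort pairs $u,v$ by their greatest common divisor $w$, and use $\sum_{w\in\cM_l}|X_w|^2=1$ for $l<n$. This gives $B_K\overline{B_b}=\sum_{l\geq0}C^*(K-l,b-l)$, and likewise for $K-1$ and $b-1$. So the difference above equals $C^*(K,b)$.
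\end{proof}

Next we remove the constraint $K+b=n_\chi$, by correlating with the primes of a large degree. Put $\beta=1/200$.

\begin{pro}\label{free}
Let $n/5\leq K\leq n/4$ and $\beta n\leq b\leq2\beta n$. Let $W=\chi(g)\alpha^{-k}\overline\alpha^{-k'}$, where $g\in G$ and $0\leq k,k'\leq\beta n$. Then $\ex\,C(K,b)W\preccurlyeq q^{-\beta n}$.
\end{pro}

\begin{proof}
We have
$$C(K,b)=\sum_{i,i'\in\{0,1\}}(-\vartheta/\alpha)^i(-\vartheta/\overline\alpha)^{i'}C^*(K-i,b-i').$$
So it suffices to prove the bound for $C^*$, in ranges enlarged by $1$. Put $j=n_\chi-K-b$. By Lemma \ref{ident},
$$\sum_{P\in\cP_j}\ex\,C^*(K+j,b)\overline{X_P}W=0.$$
Expand $C^*(K+j,b)$ as a sum over $i,i',u,v$. Since $\deg v<j$, the terms with $P\mid u$ contribute exactly $|\cP_j|q^{-j}\,\ex\,C^*(K,b)W$. It remains to show that the terms with $P\nmid u$ contribute $\preccurlyeq q^{-\beta n}$.

In these terms $u$ and $vP$ are coprime. Fix $i$, $i'$, $l=\deg u$ and $l'=\deg v$. By \eqref{mixed} and Lemma \ref{farey}, the contribution is
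$$\lesssim q^{-\min(l+i,\,l'+j)}\max(1,q^{l+l'+j-n})\leq q^{-\min(l+i,\,j)}+q^{\max(l,\,l'+j)-n}.$$
As $l\leq n-b$ and $l'+j\leq n-K$, this is acceptable when $l+i\geq\beta n$.

Suppose that $l+i<\beta n$, and fix $u$ and $v$ as well, in $O(q^{3\beta n})$ ways. By \eqref{toc}, the sum over $P$ is at most $q^{-s}\sum_P|\ex\,\chi(g_0P)\overline{c_N}|$ for some $g_0$, where $s=l'+i'+j+k'\geq j$ and $n/2\leq N\leq s$. Apply Lemma \ref{rec} with $a=\lfloor n/10\rfloor$, so that $n/20\leq t\leq n/10$, and then Lemma \ref{bilinear}(i) with $R=q^{2j-n}$. Since $n-j\geq n/5$, the sum over $P$ is
$$\preccurlyeq\max_t\left(q^{-t/2}+q^{(t+j-n)/2}\right)\ll q^{-n/40}.$$
This suffices, because $3\beta-1/40<-\beta$.
\end{proof}

From now on $K=\lfloor n/4\rfloor$, $b=\lfloor2\beta n\rfloor$ and $D=\beta n/10$.

\begin{lem}\label{restrict}
Let $e,e'$ be squarefree of degree at most $D$, and let $C_{e,e'}$ be the part of $C(K,b)$ with $e\mid u$ and $e'\mid v$. Then $\ex\,C_{e,e'}\preccurlyeq q^{-\beta n/4}$.
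\end{lem}

\begin{proof}
We may assume that $(e,e')=1$. Attach two indeterminates $x_P,y_P$ to each prime, and extend them multiplicatively. Then
$$\sum_{(u,v)=1}x_uy_v=\prod_P\frac{1-x_Py_P}{(1-x_P)(1-y_P)}.$$
Imposing the conditions $e\mid u$ and $e'\mid v$ multiplies this series by
$$\prod_{P\mid e}\frac{x_P-x_Py_P}{1-x_Py_P}\prod_{P\mid e'}\frac{y_P-x_Py_P}{1-x_Py_P}.$$
We truncate at degrees $K$ and $b$, and substitute $x_P=X_P$, $y_P=\overline{X_P}$. This gives
$$C_{e,e'}=\sum_{e_1\mid e}\sum_{e_2\mid e'}\sum_{w\mid(ee')^\infty}\frac{\gamma(e_1,e_2,w)}{|w|}X_{e_1}\overline{X_{e_2}}\,C(K-\deg we_1,\,b-\deg we_2),$$
with $\gamma\in\{0,\pm1\}$. The number of pairs $e_1,e_2$ is $\preccurlyeq1$, and so is $\sum_w|w|^{-1/2}$. If $\deg w\leq\beta n/2$ we apply Proposition \ref{free}. Otherwise $|w|^{-1/2}\leq q^{-\beta n/4}$, and the mean of $X_{e_1}\overline{X_{e_2}}C(\cdot,\cdot)$ is $\lesssim1$ by \eqref{mixed} and Lemma \ref{farey}.
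\end{proof}

To control the error in the sieve we need mean values that do not lose a factor $e^{O(\nu)}$. Call a polynomial $y$-rough if all its prime factors have degree greater than $y$. Put $y_0=(\log n)^{3/2}$.

\begin{lem}\label{ms}
\textup{(i)} Let $N\leq n/2$, and let $\theta$ be supported on the $y_0$-rough elements of $\cM_N$, with $|\theta|\leq\tau$. Then
$$\Big\|\sum_f\theta(f)\chi(f)\Big\|^2\leq\sum_f|\theta(f)|^2+q^Nn^{-10}.$$

\textup{(ii)} We have $\sum_{N\leq n/4}q^{-N}\|c_N\|^2\ll n^2$, with an absolute implied constant.
\end{lem}

\begin{proof}
For $y_0<l\leq n/2$, let $I(l)$ be the sum of $\kappa(\chi(u/v))$ over the coprime $y_0$-rough $u,v\in\cM_l$. We claim that $I(l)\leq q^{o(l)}$, uniformly as $n\to\infty$.

Choose $k=\lfloor n/2l\rfloor$ such pairs $(u_i,v_i)$ independently, each with probability $\kappa(\chi(u/v))/I(l)$. Call a prime heavy if it divides $u_1v_1$ with probability more than $n^{-3}$. There are at most $n^4$ heavy primes. With probability at least $1-k^2ln^{-3}\geq1/2$, no other prime divides two of the $u_iv_i$. In that event, each of the at most $n/y_0$ prime factors of the $u_i$ and $v_i$ is heavy, or occurs in the reduced form of $x=\prod u_i/v_i$. So each $x$ arises from at most $(2n^4)^{n/y_0}=q^{o(n)}$ such tuples. Since $\kappa$ is supermultiplicative, Lemma \ref{farey} gives
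$$\tfrac12I(l)^k\leq q^{o(n)}\sum_x\kappa(\chi(x))\leq q^{o(n)}nZ\tau(M).$$
The claim follows, as $kl\geq n/4$.

In the off-diagonal terms of (i), write $f=uw$ and $f'=vw$ with $(u,v)=1$. We have $\tau(u)\leq2^{\deg u/y_0}$ and $\sum_{w\in\cM_k}\tau(w)^2\leq(k+1)^3q^k$. So these terms contribute at most $n^3q^N\sum_{l>y_0}I(l)4^{l/y_0}q^{-l}$, which is less than $q^Nn^{-10}$.

For (ii) we use the Fej\'er kernel of length $\lfloor n/2\rfloor$. It is non-negative, so its sum over the differences of the arguments of the roots of $Q$ is at most the same sum for $\Pi_\chi$. By \eqref{expl},
$$\sum_{N\leq n/4}q^{-N}\|c_N\|^2\ll n^2+\sum_{1\leq N\leq n/2}N^2q^{-N}\Big\|\sum_{P\in\cP_N}\chi(P)\Big\|^2.$$
A term with $N>y_0$ is at most $2N$, by (i). For $N\leq y_0$, let $k=\lfloor(n-1)/N\rfloor$. The mean of $|\sum_P\chi'(P)|^{2k}$ over all characters $\chi'$ is at most $k!|\cP_N|^k$, and the conjugates of $\chi$ form a proportion $e^{-O(\nu)}$ of all characters. By H\"older's inequality the term is at most $kNe^{O(\nu/k)}=n^{1+o(1)}$. This proves (ii).
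\end{proof}

\begin{proof}[Proof of Theorem 3]
Put $y=4d+\lceil C_1\nu\rceil$, where $C_1$ is large in terms of $q$ and $C_0$. Then $y\leq D/4$ if $c_0$ is small. We use smooth sieve weights, as in \cite[Appendix D]{GT}. Fix a smooth $g:\mathbb R\to[0,1]$, supported in $[-1/2,1/2]$ and equal to $1$ on $[0,1/4]$. Factor $f=f_0f_1f_2$, where the primes dividing $f_0$, $f_1$ and $f_2$ have degrees in $[1,y_0]$, $(y_0,y]$ and $(y,\infty)$ respectively. Define
$$\theta(f)=\Big(\sum_{e\mid f_0,\ \deg e\leq D/2}\mu(e)\Big)\Big(\sum_{e\mid f_1}\mu(e)g\Big(\frac{\deg e}{D}\Big)\Big).$$
Then $\theta(f)=1$ if $f$ is $y$-rough, and $\theta(f)=0$ if $0<\deg f\leq y$. By Lemma \ref{restrict},
$$\sum_{\substack{(u,v)=1\\\deg u\leq K,\ \deg v\leq b}}\theta(u)\theta(v)\,\ex X_u\overline{X_v}\preccurlyeq q^{2D-\beta n/4}=q^{-\beta n/20},$$
which is $o(1)$ if $q_0$ is large. The term $u=v=1$ equals $1$. By \eqref{mixed} and Lemma \ref{farey}, the terms with $u\neq1$ and $v\neq1$ contribute $\lesssim q^{-y}$, which is $o(1)$. We therefore have a contradiction once we show that
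\begin{equation}\label{goal}
\sum_{1\leq N\leq n/4}\Big|\sum_{f\in\cM_N}\theta(f)\,\ex X_f\Big|\leq\frac14.
\end{equation}
We divide the polynomials $f$ into three classes.

First let $f_0\neq1$. If $\theta(f)\neq0$, then $f_0$ has a squarefree divisor of degree greater than $D/2$. By Rankin's trick, the proportion of such $f$ in $\cM_N$ is at most
$$\exp\Big(-\frac{D\log n}{4y_0}\Big)\prod_{\deg P\leq y_0}\Big(1+\frac{\sqrt n}{|P|}\Big)\leq\exp\Big(-\frac{cn}{\sqrt{\log n}}\Big)$$
for some $c>0$. By \eqref{l1} and \eqref{toc}, $\sum_{f\in\cM_N}|\ex X_f|^2\lesssim q^{-N}$. So this class contributes $o(1)$, by the Cauchy--Schwarz inequality.

Next let $f$ be $y$-rough, so that $N>y$. Since $2N<n$, all pairs of such $f,f'\in\cM_N$ with a given quotient in $G\setminus\{1\}$ have the same quotient $u/v$ in lowest terms, and $\deg u>y$. So Lemma \ref{bilinear}(i) applies with $R=q^{N-y}$. Using \eqref{toc} and Lemma \ref{rec} with $a=\lfloor y/2\rfloor$, we get
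$$\sum_{f\in\cM_N\ y\text{-rough}}|\ex X_f|\lesssim3^y\max_{y/4-1\leq t\leq y/2}\left(q^{-t/2}+q^{(t-y)/2}\right)\ll q^{-y/16}$$
for $q\geq3^{16}$. This class also contributes $o(1)$.

Finally let $f_0=1$ and $f_1\neq1$. Then $\theta(f)=\theta(f_1)$ vanishes unless $\deg\operatorname{rad}f_1>D/4$. Write $g(x)=\int\hat g(t)e^{itx}dt$, so that
$$\theta(f_1)=\int\hat g(t)\prod_{P\mid f_1}\big(1-e^{it\deg P/D}\big)dt.$$
For fixed $J\geq1$, the Cauchy--Schwarz inequality gives
$$\sum_{f_1}\frac{\theta(f_1)^2}{|f_1|}e^{J(\deg\operatorname{rad}f_1)/y}\ll\int|\hat g(t)|\prod_{\deg P\leq y}\Big(1+\frac{e^J\min(4,(t\deg P/D)^2)}{|P|-1}\Big)dt\ll_J1,$$
since the product is $(2+|t|)^{O_J(1)}$. Here and below the constants depend only on $J$. Also $\sum_{\deg f_2\leq n}1/|f_2|\ll n/y$. So the sum of $\theta(f)^2/|f|$ over this class is $\ll_J(n/y)e^{-JD/4y}$. By \eqref{toc}, the Cauchy--Schwarz inequality and both parts of Lemma \ref{ms}, the class contributes to \eqref{goal}
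$$\ll_J\frac nd\left(\Big(\frac ny\Big)^{1/2}e^{-JD/8y}+n^{-4}\right).$$
If $4d\geq C_1\nu$, then $y\leq9d$, and we take $J=1$. The contribution is then less than $1/8$, provided that the absolute constant $c_0$ is small enough. If $4d<C_1\nu$, then $y\leq3C_1n/\log n$, and the contribution is $o(1)$ when $J$ is large in terms of $C_1$. This proves \eqref{goal}, and with it the theorem.
\end{proof}

\section{The support of the limiting distribution: Proof of Theorems 1 and 2}

In this section $\sum_\alpha$ runs over the roots of $\Pi_\chi$ with multiplicity, and $z=\alpha/\sqrt q$. Let $\Gamma$ be the multiplicative group generated by $-1$ and all these $z$, for all $\chi\neq\chi_0$. Let $\widehat\Gamma$ be its compact dual group, and define $\eta_k\in\widehat\Gamma$ by $\eta_k(z)=z^k$. Removing prime powers from \eqref{expl}, we find
\begin{multline*}
k\Big(M\pi^*(k;m,a)-\sum_{b\in G}\pi^*(k;m,b)\Big)\\
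=\sum_{\chi\neq\chi_0}\overline\chi(a)\psi_k(\chi)-1_{2\mid k}\big(\#\{b\in G:b^2=a\}-1\big)q^{k/2}+O_m(q^{k/3}).
\end{multline*}
On summing over degrees we get $E(k;m,a)=F_a(\eta_k)+o(1)$ as $k\to\infty$, where
\begin{equation}\label{F}
F_a(\eta)=-\sum_{\chi\neq\chi_0}\overline\chi(a)\sum_\alpha w(\alpha)\eta(z)+\beta_a(\eta(-1)),\qquad w(\alpha)=\frac{\alpha}{\alpha-1},
\end{equation}
and $\beta_a(\pm1)\ll1$. For $\pi^*$ the same holds with $w(\alpha)=1$, and we treat the two cases together. The functions $F_a$ are real. By Weyl's criterion the $\eta_k$ equidistribute in $\widehat\Gamma$. So the limiting distribution is the image of Haar measure under $(F_{a_1},\dots,F_{a_r})$, and \emph{its support is the image of $\widehat\Gamma$}. This already gives the last assertion of Theorem 2.

Write $q=p^f$, and let $\Phi$ be the automorphism group of the field $F$, which has order $nf$. Call $\chi$ \emph{good} if its order is at least $Me^{-C_0\nu}$, where $C_0$ will be chosen below. We write $\|\cdot\|_2$ for the root mean square over all characters of $G$.

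\begin{lem}\label{dir}
For every generator $x$ of $G$ there is a homomorphism $u_x:\Gamma\to\mathbb R$ such that $u_x(z)\ll n$ for every root, and
$$n_\chi u_x(z)=\sum_{\sigma\in\Phi}\ \sum_{s\mid M^\infty,\ s\leq\sqrt M}\frac{\operatorname{Im}\chi(\sigma(x)^s)}{s}+b_x(\chi)+\Delta_x(\chi)$$
for every root of a good $\chi$. Here $\|\Delta_x\|_2\ll M^{-1/5}$, and $b_x$ depends on $x$ only through $x^{M/(q-1)}$.
\end{lem}

\begin{proof}
Fix a $p$-adic valuation $\ord$ on $\overline{\mathbb Q}$ with $\ord q=1$. Fix a non-trivial additive character of $\F_q$, and compose it with the coefficient of $T^{n-1}$ to obtain one of $F$. Let $\mathcal G(\chi)$ and $\mathcal G_0(\chi)$ be the corresponding Gauss sums of $\chi$ and of its restriction to $\F_q^*$. Sorting by that coefficient gives $\mathcal G=S_{n-1}\mathcal G_0$ if $\vartheta=0$, and $\mathcal G=-qS_{n-1}$ if $\vartheta=1$. Moreover $S_{n-1}=\pm\prod\alpha$.

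Put $\mathcal B(e^{2\pi i\theta})=\theta-1/2$ for $0<\theta<1$, and $\mathcal B(1)=0$. Stickelberger's theorem \cite[\S6.2]{Wa} states that, for a suitable generator $x_0$ of $G$ and all $\chi\neq\chi_0$,
$$\ord\mathcal G(\chi)-\frac n2=\frac1f\sum_{\sigma\in\Phi}\mathcal B(\chi(\sigma x_0)).$$
For $x=x_0^k$, let $v_x(z)$ be the mean of $\ord\rho(z)$ over the automorphisms $\rho$ of $\overline{\mathbb Q}$ with $\rho(\zeta)=\zeta^k$. This is a homomorphism on $\Gamma$. At a root we have $|v_x(z)|\leq1/2$, since $\alpha$ and $q/\alpha$ are algebraic integers. If $\chi$ is good, then by Theorem 3 the numbers $\rho(\alpha)$ are equidistributed over the roots of $\Pi_{\chi^k}$. Hence
$$n_\chi v_x(z)=\frac1f\sum_{\sigma\in\Phi}\mathcal B(\chi(\sigma x))-(1-\vartheta)\Big(\ord\mathcal G_0(\chi^k)-\frac12\Big),$$
and the last term depends only on $\chi$ and on $k$ modulo $q-1$.

We now invert the sawtooth function as H. Davenport \cite{Da} did. Put $Y=\sqrt M$ and
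$$u_x=-\pi f\sum_{k\leq Y,\ (k,M)=1}\frac{\mu(k)}{k}v_{x^k}.$$
Consider
$$\Delta(\theta)=-\pi\sum_{k\leq Y,\ (k,M)=1}\frac{\mu(k)}k\mathcal B(e^{2\pi ik\theta})-\sum_{s\mid M^\infty,\ s\leq Y}\frac{\sin2\pi s\theta}{s}.$$
Its $s$-th sine coefficient vanishes for $s\leq Y$, and is at most $\tau(s)/s$ in absolute value. So $\int_0^1\Delta^2\ll n^3/Y$. Also $\Delta^2$ has total variation $O(nY)$. Therefore the mean of $\Delta^2$ over the multiples of $1/M$ is $O(n^3M^{-1/2})$. The lemma follows, because $\chi(\sigma x)$ runs over all $M$-th roots of unity as $\chi$ varies.
\end{proof}

We now choose our parameters. Let $\mathcal A$ be the set of $\sigma\in\Phi$ for which $\sigma(T)$ is a M\"obius transformation of $T$ over $\F_q$, and let $\ell_\sigma$ be its monic denominator. Then $|\mathcal A|\leq q^4$, and the $\sigma\in\mathcal A$ with $\ell_\sigma=1$ are the symmetries of $m$.

Put $L=2q^5r^2$, and let $M_1$ be the product of the primes $\ell>L$ dividing $M$. By Zsigmondy's theorem $M$ has a prime factor $\equiv1\bmod n$, so $M_1>1$. Let $\cS$ be the set of $s\leq\sqrt M$ with $s\mid M^\infty$ and $(s,M_1)=1$. These integers have no prime factor above $L$. Hence $|\cS|\lesssim1$ and $\sum_{s\in\cS}s^{-1/2}\ll1$.

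Let $S$ and $B$ be constants, large in terms of $q$ and $r$. Choose an integer $N=B\nu+O(1)$ such that
\begin{align}
a_j&\neq\lambda_\sigma^{-N}\sigma(a_i)&&\text{for all $i\neq j$ and all symmetries $\sigma$,}\label{N1}\\
a_j/\sigma(a_i)&\notin\F_q^*\ell_\sigma^N&&\text{for all $i,j$ and all $\sigma\in\mathcal A$ with $\ell_\sigma\neq1$.}\label{N2}
\end{align}
This is possible. By non-degeneracy, \eqref{N1} holds on a residue class modulo $q-1$, and each triple $i,j,\sigma$ in \eqref{N2} excludes at most one $N<n$. Take $C_0$ so large that the proportion of characters that are not good, which is at most $\tau(M)e^{-C_0\nu}$, is less than $q^{-10N}$. The constants implied by $\lesssim$ below do not depend on $B$ or $C_0$.

Let $\mathcal T$ be the union of the cosets $\F_q^*a_j\sigma(a_i)^{-1}\ell_\sigma^{-N}$, over all $i,j$ and $\sigma\in\mathcal A$. Then $|\mathcal T|\leq L/2$. For each prime $\ell\mid M_1$, choose $g_\ell\in G$ of order $\ell$ which is not the $\ell$-primary component of any element of $\mathcal T$. For $\delta\mid M_1$ put $g_\delta=\prod_{\ell\mid\delta}g_\ell$. Thus
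\begin{equation}\label{delta}
g_\delta\in\mathcal T\quad\text{only if}\quad\delta=1.
\end{equation}
Let $\mathcal C$ consist of the products of an element of $\F_q^*$ and at most four elements of the form $\sigma(a_j)^{\pm s}$ or $\sigma(g_\delta)^{\pm s}$, with $\sigma\in\Phi$ and $s\in\cS$. Then $|\mathcal C|\lesssim1$.

A \emph{relation} is a congruence
$$P^s\equiv c\,\sigma(P')\bmod m,$$
where $P,P'$ are primes with degrees in $(N/2,N]$, $s\in\pm\cS$, $|s|\leq S$, $\sigma\in\Phi$ and $c\in\mathcal C$. It is \emph{forced} if $s=1$, $\sigma\in\mathcal A$ and $c\in\F_q^*\ell_\sigma^{\deg P}$. We call $P$ \emph{exceptional} if it stands on the left of a relation that is not forced.

\begin{lem}\label{exc}
The number of exceptional primes is $\lesssim q^{9N/10}$.
\end{lem}

\begin{proof}
We may fix $s$, $\sigma$ and $c$. Let $V_N$ be the space of polynomials of degree at most $N$. The height of a rational function is the larger of the degrees of its numerator and denominator. Since $N=o(n)$, a congruence modulo $m$ between rational functions of height $O(SN)$ is an equality.

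Suppose that $s\neq1$. The powers $P^s$ lie in the additive group $c\sigma(V_N)$, which has $q^{N+1}$ elements. It suffices to show that each non-zero difference $R=P_1^s-P_2^s$ arises from at most $q^{o(N)}$ pairs, since then there are at most $q^{N/2+o(N)}$ primes $P$. If $s<0$, then $P_1$ and $P_2$ are the poles of $R$. If $s\geq2$, then $h=P_1-P_2$ is one of the $q^{o(N)}$ divisors of $R$. Given $h$, the prime $P_2$ is a root of $(x+h)^s-x^s-R$, which has degree $s-1$ in $x$ because $p\nmid s$.

Suppose that $s=1$ and $\sigma\in\mathcal A$. Then $\sigma(P')=\ell_\sigma^{-\deg P'}P''$, where $P''$ is irreducible of the same degree as $P'$. If $P''\in\F_q^*P$, the relation is forced. Otherwise Lemma \ref{farey} leaves $O(1)$ solutions for each pair of degrees.

Finally suppose that $s=1$ and that there are at least $q^{9N/10}$ solutions. We show that $\sigma\in\mathcal A$. The $\F_q$-space $W=\{h\in V_N:c\sigma(h)\in V_N\}$ has codimension at most $N/10+1$ in $V_N$. So for each $i\leq3N/4$ there is a non-zero $h$ with $h\in W$ and $T^ih\in W$. Hence $\sigma(T)^i$ is congruent to a rational function $R_i$ of height at most $N$. The congruences $R_{i+1}\equiv R_iR_1$ are equalities, so $R_1^i$ has height at most $N$ for $i=\lfloor3N/4\rfloor$. Thus $R_1$ has height at most $1$. It is not constant, since $\sigma(T)\notin\F_q$.
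\end{proof}

The next proposition provides one direction in $\widehat\Gamma$ for each contestant.

\begin{pro}\label{jac}
There are homomorphisms $U_1,\dots,U_r:\Gamma\to\mathbb R$ such that
$$\sum_{\chi\neq\chi_0}\sum_\alpha U_j(z)^2\lesssim\frac1M,$$
and such that the numbers
$$J_{ij}=\sqrt{-1}\sum_{\chi\neq\chi_0}\overline\chi(a_i)\sum_\alpha w(\alpha)z^NU_j(z)$$
satisfy $|J_{ij}-1_{i=j}|\leq1/(4r)$.
\end{pro}

\begin{proof}
Consider the condition on $P\in\cP_N$ that $g_\delta P/a_j$ generates $G$ for every $\delta\mid M_1$. For each $\ell\mid M$ it excludes one coset of the $\ell$-th powers, or at most two if $\ell>L$. Its indicator function on $G$ therefore has mean at least $2^{-\omega(M)}$, and the absolute values of its Fourier coefficients sum to at most $3^{\omega(M)}$. By \eqref{expl}, $\sum_{P\in\cP_N}\chi(P)\ll nq^{N/2}$ for $\chi\neq\chi_0$. So if $B$ is large, Lemma \ref{exc} lets us choose sets $\mathcal X_j\subset\cP_N$ of non-exceptional primes satisfying the condition, all of the same size $X\gtrsim q^N$. Put
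$$U_j'=\sum_{P\in\mathcal X_j}\sum_{\delta\mid M_1}\mu(\delta)\,u_{g_\delta P/a_j}.$$
Then $U_j'(z)\lesssim q^N$ for every root. In Lemma \ref{dir}, the sum over $\delta$ cancels the terms with $(s,M_1)>1$. It also cancels $b_x$, because $M_1>1$ and $g_\delta^{M/(q-1)}=1$. Hence $n_\chi U_j'(z)=V_j(\chi)+\Delta_j'(\chi)$ for good $\chi$, where $\|\Delta_j'\|_2\leq M^{-1/6}$ and
$$V_j(\chi)=\sum_{P\in\mathcal X_j}\sum_{\delta\mid M_1}\mu(\delta)\sum_{\sigma\in\Phi}\sum_{s\in\cS}\frac1s\operatorname{Im}\chi\big(\sigma(g_\delta P/a_j)^s\big).$$
The map $P\mapsto P^s$ is at most $s$ to one on $G$, so orthogonality gives $\|V_j\|_2\lesssim q^{N/2}$. Since the characters that are not good are so few, it follows that
\begin{equation}\label{U2}
\sum_{\chi\neq\chi_0}\sum_\alpha U_j'(z)^2\lesssim Mq^N.
\end{equation}

Put $Y(\chi)=-\sum_\alpha w(\alpha)\alpha^N$ for $\chi\neq\chi_0$, and $Y(\chi_0)=0$. By \eqref{expl}, for $\chi\neq\chi_0$ we have
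\begin{equation}\label{Y}
Y(\chi)=\sum_{1\leq k\leq N}\psi_k(\chi)+O(n)\ \text{ for }\pi,\qquad Y(\chi)=\psi_N(\chi)+O(1)\ \text{ for }\pi^*.
\end{equation}
Let $\cP$ be the set of non-exceptional primes with degree in $(N/2,N]$ in the first case, and with degree $N$ in the second. Put $Y_0(\chi)=\sum_{P'\in\cP}\chi(P')\deg P'$. By orthogonality and Lemma \ref{exc}, $\|Y-Y_0\|_2\lesssim q^{9N/20}$.

Let $J_{ij}'$ be defined as $J_{ij}$, with $U_j'$ in place of $U_j$. The estimates above and the Cauchy--Schwarz inequality give
$$\frac{q^{N/2}}{M}J_{ij}'=-\frac{\sqrt{-1}}{M}\sum_\chi\overline\chi(a_i)Y_0(\chi)\frac{V_j(\chi)}{n_\chi}+O\big(e^{O(\nu)}q^{19N/20}\big),$$
where the sum is over all characters. We have
$$\frac1{n_\chi}=\frac1{n-1}\Big(1+\frac{1}{(n-2)(q-1)}\sum_{c\in\F_q^*}\chi(c)\Big).$$
By orthogonality, the main term therefore equals
\begin{equation}\label{main}
\frac{1}{2(n-1)}\sum_{s\in\pm\cS}\frac1s\Big(R(s,1)+\frac{1}{(n-2)(q-1)}\sum_{c\in\F_q^*}R(s,c)\Big).
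\end{equation}
Here $R(s,c)$ is the sum of $\mu(\delta)\deg P'$ over the solutions of
\begin{equation}\label{coll}
cP'/a_i\equiv\sigma(g_\delta P/a_j)^s,\qquad P\in\mathcal X_j,\ \ \delta\mid M_1,\ \ \sigma\in\Phi,\ \ P'\in\cP.
\end{equation}

We claim that $R(s,c)\ll XN$ uniformly, with a constant independent of $S$. Fix $P$ and one solution $(\delta_0,\sigma_0,P_0')$. Any solution $(\delta,\sigma,P')$ gives the relation
$$P_0'\equiv c'\sigma'(P'),\qquad\sigma'=\sigma_0\sigma^{-1},\qquad c'=\frac{a_i}{c}\,\sigma'\Big(\frac c{a_i}\Big)\,\sigma_0\Big(\frac{g_{\delta_0}}{g_\delta}\Big)^s\in\mathcal C.$$
It is forced, since $P_0'$ is not exceptional. So there are $O(1)$ possibilities for $(\sigma',c')$. Each determines $\sigma$, $P'$ and $g_\delta^s$, and hence also $\delta$, because $(s,M_1)=1$. This proves the claim. It follows that the terms of the sum in \eqref{main} with $|s|>S$, together with the sums over $c$, contribute $O(XN(S^{-1/2}+1/n))$ to that sum.

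Now let $|s|\leq S$ and $c=1$, and put $\sigma'=\sigma^{-1}$. Then \eqref{coll} is the relation
$$P^s\equiv(a_j/g_\delta)^s\sigma'(a_i)^{-1}\sigma'(P'),$$
and it is forced since $P$ is not exceptional. Thus $s=1$, $\sigma'\in\mathcal A$ and $a_j/(g_\delta\sigma'(a_i))\in\F_q^*\ell_{\sigma'}^N$. By \eqref{delta} we have $\delta=1$. By \eqref{N2}, $\sigma'$ is then a symmetry, and $a_j/\sigma'(a_i)$ is a constant. The relation is now an equality of polynomials, and comparing leading coefficients gives $a_j=\lambda_{\sigma'}^{-N}\sigma'(a_i)$. By \eqref{N1} this forces $i=j$. When $i=j$ every solution has positive weight, and $\sigma=\mathrm{id}$, $P'=P$ is a solution for each $P$.

Put $H=Mq^{-N/2}XN/(2n-2)$, so that $H\gtrsim Mq^{N/2}$. If $S$ and $B$ are large enough, we have shown that
$$\left|J_{ij}'/H-\kappa_j1_{i=j}\right|\leq1/(4r)$$
for certain numbers $\kappa_j\geq1$. We take $U_j=U_j'/(\kappa_jH)$ and use \eqref{U2}.
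\end{proof}

\begin{proof}[Proof of Theorem 2]
For ${\bf t}\in\mathbb R^r$, define $\eta_{\bf t}\in\widehat\Gamma$ by
$$\eta_{\bf t}(z)=z^N\exp\Big(-\sqrt{-1}\sum_jt_jU_j(z)\Big).$$
Each class modulo $m$ contains at most one polynomial of degree at most $N$. So \eqref{Y} and orthogonality give $F_{a_i}(\eta_{\bf 0})\ll nMq^{-N/2}$. Note also that $U_j(-1)=0$. Expanding the exponential in \eqref{F} and using Proposition \ref{jac}, we obtain $(F_{a_i}(\eta_{\bf t}))_{i\leq r}={\bf t}+{\bf e}({\bf t})$, where ${\bf e}$ is continuous and
$$|{\bf e}({\bf t})|_\infty\leq\frac{|{\bf t}|_\infty}{4}+e^{O(\nu)}\frac{|{\bf t}|_\infty^2}{M}+O(nMq^{-N/2}).$$
Put $V=q^ne^{-C\nu}$. The constant in $e^{O(\nu)}$ does not depend on $B$. So we may choose first $C$ and then $B$ so large that $|{\bf e}({\bf t})|_\infty\leq V$ on the cube $|{\bf t}|_\infty\leq2V$. If $|{\bf x}|_\infty\leq V$, then ${\bf t}\mapsto{\bf x}-{\bf e}({\bf t})$ maps this cube into itself, and has a fixed point by Brouwer's theorem. Hence ${\bf x}$ lies in the image of $\widehat\Gamma$, which is the support.
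\end{proof}

\begin{proof}[Proof of Theorem 1]
By Theorem 2, the open set $\{x_1>x_2>\dots>x_r\}$ meets the support of the limiting distribution, and so has positive measure. The lower density of the degrees at which the vector of error terms lies in an open set is at least the measure of that set.
\end{proof}

\end{document}
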